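\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\F{\mathcal{F}}
\def\D{\mathcal{D}}
\def\Bad{\mathcal{B}}
\def\H{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}

\title{On the optimal quantitative isoperimetric inequality in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the ratio $\delta(\Omega)/\lambda^2(\Omega)$ between the isoperimetric deficit and the squared Fraenkel asymmetry of a set $\Omega\subset\R^N$. We show that it has a minimizer, different from a ball, for every $N$; this was known for $N=2$. We then prove that the optimal constant $C_N^*$ of the quantitative isoperimetric inequality grows linearly with $N$, and that $C_N^*/N$ converges to the optimal constant in the $L^1$ stability of the Gaussian logarithmic Sobolev inequality.
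\end{abstract}

\section{Introduction}

The quantitative isoperimetric inequality has by now several proofs, but little is known about its best constant, especially outside the plane. For a Borel set $\Omega\subset\R^N$ of positive finite measure, let $B^\Omega$ be a ball with the same measure and let $P$ denote De Giorgi's perimeter. The \emph{isoperimetric deficit} and the \emph{Fraenkel asymmetry} are
$$
\delta(\Omega)=\frac{P(\Omega)}{P(B^\Omega)}-1,\qquad
\la(\Omega)=\min_{y\in\R^N}\frac{|\Omega\Delta(B^\Omega+y)|}{|\Omega|}.
$$
Fusco, Maggi and Pratelli \cite{FMP} proved that $\la^2(\Omega)\le C_N\,\delta(\Omega)$ for a finite constant $C_N$. The smallest such constant is given by
$$
\frac1{C_N^*}=\inf\{\F(\Omega):\la(\Omega)>0\},\qquad \F(\Omega)=\frac{\delta(\Omega)}{\la^2(\Omega)}.
$$
Bianchini, Croce and Henrot \cite{BCH} showed that this infimum is attained when $N=2$. Our first result removes the restriction on the dimension.

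\begin{thm}\label{thm1}
For every $N\ge2$ the functional $\F$ has a minimizer among the subsets of $\R^N$ which are not balls. Moreover, for every $N\ge3$,
$$
C_N^*>\frac{2N^2}{N+1}.
$$
\end{thm}

Cicalese and Leonardi \cite{CL2} proved that, in any dimension, $\F$ has a minimum among sets whose asymmetry is at least a given positive number. What was missing is a reason why minimizing sequences do not converge to a ball. In the plane this follows from the exact value of the lower limit of $\F$ at the ball \cite{CL1,BCH}. We shall see that for $N\ge3$ the exact value is not needed: a cylinder with two hemispherical ends, the analogue of the stadium of \cite{AFN}, does better than a simple lower bound for this limit.

Our second result determines the behaviour of $C_N^*$ in high dimension. The mass transportation proof of Figalli, Maggi and Pratelli \cite{FiMP} bounds $C_N^*$ by a high power of $N$, and to our knowledge the correct order was not known. Let $\gamma$ be the standard Gaussian measure on $\R^k$, and let $e_b(x)=e^{b\cdot x-|b|^2/2}$. We call $u:\R^k\to[0,\infty)$ \emph{admissible} if it is Lipschitz with compact support, and we set
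$$
\D(u)=2\int|\nabla u|^2d\gamma-\int u^2\log u^2\,d\gamma .
$$
Gross's logarithmic Sobolev inequality says that $\D(u)\ge0$ when $\int u^2d\gamma=1$. Let $K^*$ be the smallest constant, possibly infinite, such that
\begin{equation}\label{LS}
\Big(\inf_{b\in\R^k}\int|u^2-e_b|\,d\gamma\Big)^2\le K^*\,\D(u)
\end{equation}
for all $k\ge1$ and all admissible $u$ with $\int u^2d\gamma=1$.

\begin{thm}\label{thm2}
There is a universal constant $C$ such that every $\Omega\subset\R^N$, $N\ge2$, satisfies
$$
\la^2(\Omega)\le C\,N\,\delta(\Omega).
$$
More precisely, $2.05\le K^*<\infty$ and
$$
\lim_{N\to\infty}\frac{C_N^*}{N}=K^*.
$$
\end{thm}

The closest earlier work is that of Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL}. They found the optimal order in $N$ of the stability constant of the $L^2$ Sobolev inequality, and deduced a dimension-free $L^2$ stability for the logarithmic Sobolev inequality, which implies $K^*<\infty$; see also \cite{ZZ} for the dimensional dependence in Sobolev stability. We do not use their theorems, but we borrow two of their ideas. One is to treat separately the small and the large values of the perturbation. The other, which they credit to Christ, is to reach a neighbourhood of the optimizers by a continuous rearrangement. We also use the identity of Fusco and Julin \cite{FJ} relating the deficit to the oscillation of the normal. What allows us to work with arbitrary sets is a cutting procedure in the variable $z=|x|^{(N-1)/2}$ (Lemma \ref{cut}), together with a duality estimate which extracts a Dirichlet integral from the perimeter (Lemma \ref{dir}).

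In Section \ref{sec2} we exclude sequences converging to a ball and prove Theorem \ref{thm1}. Section \ref{sec3} contains the two lemmas just mentioned. In Section \ref{sec4} we study sets close to a ball, uniformly in $N$, and obtain the linear bound. The limit of $C_N^*/N$ is computed in Section \ref{sec5}. The last section gives a property of the optimal sets and describes what remains open. In particular, we do not compute $K^*$, nor $C_N^*$ for a given $N$.

\medskip
\noindent\emph{Notation.} We write $n=N-1$. The unit ball is $B$, and $B_y=B+y$. The uniform probability measure on $\Sp=\partial B$ is $\sigma$, and $\|\cdot\|$ is the norm of $L^2(\sigma)$. We set
$$
v(\Omega)=\frac{|\Omega|}{|B|},\qquad p(\Omega)=\frac{P(\Omega)}{P(B)},\qquad m(\Omega)=\max_y v(\Omega\cap B_y).
$$
If $v(\Omega)=1$, then $\delta(\Omega)=p(\Omega)-1$ and $\la(\Omega)=2-2m(\Omega)$. Recall that the eigenvalues of $-\Delta$ on $\Sp$ are $0,\ n,\ 2N,\dots$, and that the second eigenspace is spanned by the coordinates.

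\section{Sequences converging to a ball and existence theorem}\label{sec2}

Let $\F_0$ be the infimum of $\liminf_j\F(\Omega_j)$ over all sequences with $0<\la(\Omega_j)\to0$. We use two results of Cicalese and Leonardi.

\begin{thm}[\cite{CL1,CL2}]\label{CL}
Let $N\ge2$.
\begin{enumerate}
\item There are sets $\Omega_j$ with $v(\Omega_j)=1$, $\la(\Omega_j)>0$ and $\F(\Omega_j)\to\F_0$, such that $\partial\Omega_j=\{(1+u_j(\theta))\theta:\theta\in\Sp\}$ and $u_j\to0$ in $C^1(\Sp)$.
\item For every $\alpha\in(0,1)$, $\F$ has a minimum on $\{\Omega:\la(\Omega)\ge\alpha\}$.
\end{enumerate}
\end{thm}

The next bound comes from Fuglede's expansion \cite{Fu}.

\begin{lemma}\label{ball}
We have $\F_0\ge (N+1)/(2N^2)$.
\end{lemma}

\begin{proof}
Take the sets of Theorem \ref{CL}(1). Their barycentres tend to $0$, so we may translate them to the origin; the boundaries remain radial graphs with $u_j\to0$ in $C^1$. We drop the index $j$. The volume and barycentre conditions give
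$$
\int u\,d\sigma=-\frac n2\|u\|^2+o(\|u\|^2),\qquad \int u\,\theta\,d\sigma=O(\|u\|^2).
$$
Hence $\|\nabla u\|^2\ge(2N-o(1))\|u\|^2$, and
\begin{align*}
\delta&=\int(1+u)^{n-1}\sqrt{(1+u)^2+|\nabla u|^2}\,d\sigma-1\\
&=\frac12\big(\|\nabla u\|^2-n\|u\|^2\big)+o(\|\nabla u\|^2)\ge\Big(\frac{N+1}2-o(1)\Big)\|u\|^2 .
\end{align*}
On the other hand, $\la\le\int|(1+u)^N-1|\,d\sigma\le(N+o(1))\|u\|$.
\end{proof}

\begin{prop}\label{capsule}
Let $S_N$ be the set of points at distance less than $R=(2/7)^{1/N}$ from a segment, whose length is chosen so that $v(S_N)=1$. Then
$$
\F(S_N)<\frac{N+1}{2N^2}\quad\text{for all }N\ge3,\qquad\text{and}\qquad\limsup_{N\to\infty}N\F(S_N)<\frac1{2.05}.
$$
\end{prop}

\begin{proof}
Put $\ell=\log(7/2)$ and $t=1/N$. The two hemispheres have normalized volume $2/7$ and the cylindrical part has normalized volume $5/7$. Therefore $p(S_N)=R^{-1}(\frac27+\frac nN\frac57)=e^{\ell t}(1-\frac57t)$, and
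\begin{equation}\label{dS}
N\delta(S_N)=\sum_{j\ge1}\frac{(\ell t)^{j-1}}{(j-1)!}\Big(\frac\ell j-\frac57\Big)\le0.5385-0.11\,t-0.23\,t^2,
\end{equation}
because all the terms with $j\ge2$ are negative.

In suitable coordinates $x=(x',x_N)$, the set $S_N$ lies in the cylinder $\{|x'|<R\}$. Slicing orthogonally to the axis shows that the intersection of a unit ball with this cylinder is largest when the centre is on the axis. Thus $\la(S_N)\ge2\pi_N$, where $\pi_N=v(B\cap\{|x'|>R\})$.

For $N=3$ we have $\pi_3^2=(1-R^2)^3>0.181$ and $\delta(S_3)=\frac{16}{21}(7/2)^{1/3}-1<0.157$. Hence $\F(S_3)<0.217<2/9$.

Let $N\ge4$. The substitution $|x'|=e^{-st}$ gives
$$
\pi_N=\frac{2\,\Gamma(N/2)}{\sqrt\pi\,\Gamma(n/2)}\int_0^\ell e^{-s+st}\sqrt{1-e^{-2st}}\,ds .
$$
We use Watson's inequality $\Gamma(y+1)\ge\sqrt{y+1/4}\;\Gamma(y+1/2)$, valid for $y\ge0$ (see \cite{W}), and the inequality $1-e^{-y}\ge ye^{-y/2}$. They yield
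$$
\pi_N\ge\frac2{\sqrt\pi}\sqrt{1-\tfrac32t}\int_0^\ell\sqrt s\,e^{-s}\Big(1+\frac{st}2\Big)ds .
$$
The power series of the exponential gives $\int_0^\ell s^{1/2}e^{-s}ds=0.46589\ldots$, and then an integration by parts gives $\int_0^\ell s^{3/2}e^{-s}ds=0.29822\ldots$ It follows that
\begin{equation}\label{lS}
\pi_N^2\ge0.2763\,(1-1.5\,t)(1+0.64\,t).
\end{equation}
Since $\F(S_N)\le\delta(S_N)/(4\pi_N^2)$, it suffices to show that $N\delta(S_N)<2(1+t)\pi_N^2$. By \eqref{dS} and \eqref{lS},
$$
2(1+t)\pi_N^2-N\delta(S_N)\ge0.014+0.187\,t-0.776\,t^2-0.531\,t^3 .
$$
The right-hand side is concave on $[0,1/4]$ and positive at both ends. Finally, \eqref{dS} and \eqref{lS} give $\limsup N\F(S_N)\le0.5385/1.1052<1/2.05$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The case $N=2$ is the main theorem of \cite{BCH}. Let $N\ge3$. Lemma \ref{ball} and Proposition \ref{capsule} show that $\F(S_N)<\F_0$. Hence there is $\alpha\in(0,1)$ such that $\F(\Omega)>\F(S_N)$ whenever $0<\la(\Omega)<\alpha$. The set provided by Theorem \ref{CL}(2) is then a global minimizer. The bound on $C_N^*$ follows from Proposition \ref{capsule}.
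\end{proof}

\section{A splitting of the deficit in polar coordinates}\label{sec3}

From now on $N\ge3$, and all sets are bounded and of finite perimeter. This is no restriction: $\delta$ and $\la$ pass to the limit along the intersections of $\Omega$ with a suitable sequence of large balls. For a set of arbitrary volume we define
$$
D(\Omega)=n\big(p(\Omega)-v(\Omega)\big),
$$
so that $D=n\delta$ when $v=1$. The isoperimetric inequality $p\ge v^{n/N}$ implies
\begin{equation}\label{iso}
D(\Omega)\ge\frac nN\,v(\Omega)\log\frac1{v(\Omega)} .
\end{equation}

We describe a point $x$ by $\theta=x/|x|$ and $z=|x|^{n/2}$. The symbol $\iint$ denotes integration with respect to $dz\,d\sigma(\theta)$. With $q=2+2/n\le3$, the normalized volume element is $dv=qz^{q-1}dz\,d\sigma$. For $\zeta:\Sp\to[0,\infty)$ we write $\Omega_\zeta=\{z<\zeta(\theta)\}$.

By the slicing theory of $BV$ functions \cite[Section 3.11]{AFP}, almost every ray meets $\Omega$, up to a null set, in a union of intervals which is locally finite in $(0,\infty)$. We call their left endpoints \emph{entry points} and their right endpoints \emph{exit points}. If $\nu$ is the outer normal and $\varphi\ge0$, then
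\begin{equation}\label{slice}
\frac1{P(B)}\int_{\partial^*\Omega}\varphi\,(\nu\cdot\theta)_+\,d\H^n=\int_\Sp\sum_{\text{exit points}}\varphi\,z^2\,d\sigma,
\end{equation}
and the same holds for $(\nu\cdot\theta)_-$ and the entry points. For an interval $I$ we set
$$
\beta_I=\frac1{P(B)}\int_{\partial^*\Omega\cap\{z\in I\}}(1-\nu\cdot\theta)\,d\H^n,\qquad
\iota_I=\int_\Sp\sum_{\text{entry points in }I}z^2\,d\sigma,
$$
and $\beta(\Omega)=\beta_{(0,\infty)}$. Since $1-\nu\cdot\theta\ge2(\nu\cdot\theta)_-$, we have
\begin{equation}\label{entry}
\beta_I\ge2\iota_I .
\end{equation}

As in \cite{FJ}, we apply the divergence theorem to the field $x/|x|$. This gives $p(\Omega)=\beta(\Omega)+\iint_\Omega2z$, that is,
\begin{equation}\label{id}
D(\Omega)=n\beta(\Omega)-\iint_\Omega w(z),
\end{equation}
where
$$
w=\Phi',\qquad \Phi(z)=n(z^q-z^2).
$$
We have $w=w_0+2z^{q-1}$ with $w_0(z)=2nz(z^{2/n}-1)$. On bounded intervals, $w$ and $w_0$ are bounded independently of $N$, and $\Phi(z)\to z^2\log z^2$ uniformly as $N\to\infty$.

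We first cut a set along a sphere and slide the outer part back to the origin. For $T\ge1$ let
$$
\Omega^-=\Omega\cap\{z<T\},\qquad\Omega^+=\{(z-T,\theta):(z,\theta)\in\Omega,\ z>T\}.
$$

\begin{lemma}\label{cut}
We have $\beta(\Omega^-)=\beta_{(0,T)}$ and $\beta(\Omega^+)\le\beta_{[T,\infty)}-\iota_{[T,2T]}$. Moreover,
\begin{equation}\label{wdiff}
w(z)-w(z-T)\le4T\,z^{2/n}(\log z+2)\qquad\text{for }z>T.
\end{equation}
\end{lemma}

\begin{proof}
The part of $\partial^*\Omega^-$ lying on $\{z=T\}$ has normal $\theta$, which gives the first identity.

The map $z\mapsto z-T$ is a diffeomorphism of $\{z>T\}$ onto $\R^N\setminus\{0\}$, and a point carries no perimeter. In terms of the radius it reads $r\mapsto r'$, where $(r'/r)^{n/2}=\kappa:=1-T/z$ and $dr'/dr=(r/r')^{n/2-1}$. Let $A$ and $L$ be the radial and tangential parts of $\nu$. The map multiplies the radial part of $\nu\,d\H^n$ by $(r'/r)^n=\kappa^2$, and the tangential part by $(r'/r)^{n-1}dr'/dr=\kappa$. The integrand $1-A$ of $\beta$ is thus replaced by
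$$
\sqrt{\kappa^4A^2+\kappa^2|L|^2}-\kappa^2A .
$$
This expression is nondecreasing in $\kappa$. That is clear if $A\le0$, and if $A>0$ it equals $|L|^2/(\sqrt{A^2+|L|^2/\kappa^2}+A)$. So it is at most $1-A$. If $A<0$ and $z\le2T$, then $\kappa\le1/2$, and it is at most $(1-A)/2\le(1-A)-|A|$. The points with $z=T$ do not contribute to $\beta(\Omega^+)$. Together with \eqref{slice}, this proves the second assertion.

Finally, $w'(z)=2n(z^{2/n}-1)+(6+4/n)z^{2/n}$ is increasing, and it is at most $4z^{2/n}(\log z+2)$ for $z\ge1$. This gives \eqref{wdiff}.
\end{proof}

Next we associate with $\Omega$, and with two numbers $0<a<T$, the function
\begin{equation}\label{zeta}
\zeta(\theta)=a+\int_a^T\chi_\Omega(z,\theta)\,dz\in[a,T].
\end{equation}
On a ray with no entry point in $(a,T)$, the sets $\Omega$ and $\Omega_\zeta$ coincide for $a<z<T$. In general $\zeta$ does not belong to $H^1(\Sp)$, so we regularize it.

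\begin{lemma}\label{dir}
Let $\ep>0$ and $g=(1-\frac\ep N\Delta)^{-1}\zeta$. Then $g$ is Lipschitz and $a\le g\le T$. If $N$ is large enough, depending only on $a$, $T$ and $\ep$, then
\begin{equation}\label{dir1}
(1+\ep)\,n^2\beta_{(a,T)}\ \ge\ 2\int\zeta\,(-\Delta g)\,d\sigma\ =\ 2\|\nabla g\|^2+\frac{2N}\ep\|\zeta-g\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\beta=\beta_{(a,T)}$. Let $\psi$ be a smooth function on $\Sp$, and suppose that $X=\frac2n\nabla\psi$ satisfies $|X|^2\le sa^2$ for some $s\le1$. On the shell $\{a<z<T\}$ the field $Y=X/z$ is tangent to the spheres and $|Y|^2\le s$. Since $\sqrt{1-|Y|^2}\,\theta-Y$ is a unit vector, and $1-\sqrt{1-y}\le\frac12y(1+y)$ on $[0,1]$, we have
$$
1-\nu\cdot\theta\ge-Y\cdot\nu-\frac{1+s}2|Y|^2(\nu\cdot\theta)_+ .
$$
We integrate this over the part of $\partial^*\Omega$ in the shell and divide by $P(B)$. By the divergence theorem, the first term on the right gives $\frac4{n^2}\int\zeta(-\Delta\psi)\,d\sigma$. On each ray, the number of exit points in $(a,T)$ exceeds the number of entry points by at most one. Hence, by \eqref{slice} and \eqref{entry}, the integral of $|Y|^2(\nu\cdot\theta)_+$ is at most $\|X\|^2+s\,\iota_{(a,T)}\le\|X\|^2+s\beta/2$. Therefore
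$$
(1+s)\,n^2\beta\ge4\int\zeta(-\Delta\psi)\,d\sigma-2(1+s)\|\nabla\psi\|^2 .
$$
Replacing $\psi$ by $\psi/(1+s)$ we obtain
\begin{equation}\label{dual}
(1+s)^2n^2\beta\ge4\int\zeta(-\Delta\psi)\,d\sigma-2\|\nabla\psi\|^2 .
\end{equation}

Let $P_t$ be the heat semigroup of $\Sp$, so that $g=\int_0^\infty e^{-t}P_{\ep t/N}\zeta\,dt$. In particular $a\le g\le T$. As the Ricci curvature is nonnegative, $|\nabla P_t\zeta|\le T/\sqrt{2t}$ (see \cite[Section 4.7]{BGL}). It follows that $|\nabla P_tg|^2\le\pi T^2N/(2\ep)$ for all $t\ge0$. We may thus apply \eqref{dual} to $\psi=P_tg$ with $s=2\pi T^2N/(\ep a^2n^2)$, which tends to $0$ as $N\to\infty$, and then let $t\to0$. The identity in \eqref{dir1} follows from $\zeta=g-\frac\ep N\Delta g$. It shows that $\|\nabla g\|^2\le\int\zeta(-\Delta g)\,d\sigma$, which completes the proof.
\end{proof}

We shall also need to move a set continuously towards a ball.

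\begin{lemma}\label{flow}
There is a family $(\Omega_t)_{t\ge0}$ of bounded sets, continuous in $L^1$, such that $\Omega_0=\Omega$, $v(\Omega_t)=v(\Omega)$, $p(\Omega_t)\le p(\Omega)$, and $\Omega_t$ converges in $L^1$ to a ball as $t\to\infty$.
\end{lemma}

\begin{proof}
The polarization $\Omega^H$ with respect to a half-space $H$ has the same volume as $\Omega$ and no larger perimeter, and a suitable sequence of iterated polarizations converges in $L^1$ to a ball \cite{BS,VS}. Now $\Omega^H$ depends continuously on $H$, and $\Omega^H=\Omega$ if $\Omega\subset H$. Translating $H$ therefore joins $\Omega$ to $\Omega^H$ through polarizations of $\Omega$. We concatenate these paths.
\end{proof}

\section{Sets close to a ball in high dimension}\label{sec4}

The point of the next proposition is that the size of the neighbourhood does not depend on $N$.

\begin{prop}\label{local}
For every $c<1/2$ there are $\la_0>0$ and $N_0$ such that, if $N\ge N_0$ and $\la(\Omega)<\la_0$, then $n\,\delta(\Omega)\ge c\,\la^2(\Omega)$.
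\end{prop}

\begin{proof}
Fix a small $\ep>0$ and put
$$
a=\ep,\qquad T=1+\ep,\qquad h=\ep^3 .
$$
The letter $C$ denotes universal constants, while $\la_0$ and $N_0$ depend on $\ep$ only. We assume that $v(\Omega)=1$ and that $D(\Omega)\le\la^2$, where $\la=\la(\Omega)$; otherwise there is nothing to prove.

\emph{Step 1. Choice of the origin.} Let $\omega(x)=1-1/\min\{\max\{z,a\},T\}$. We translate $\Omega$ so that $y\mapsto\int_\Omega\omega(x-y)\,dx$ attains its minimum at $y=0$. Since $d\omega/dz=z^{-2}=|x|^{-n}$ on $(a,T)$, the vanishing of the gradient at $y=0$ reads
\begin{equation}\label{orth}
\int\zeta(\theta)\,\theta\,d\sigma=0,
\end{equation}
with $\zeta$ as in \eqref{zeta}. The function $\omega$ has the sign of $z-1$, so $\int_\Omega\omega\,dv-\int_B\omega\,dv=\int_{\Omega\Delta B}|\omega|\,dv$. Comparing the origin with the centre of a ball which realizes the asymmetry, we get $\int_{\Omega\Delta B}|\omega|\,dv\le\la/a$. Also $v(\{|\omega|<t\})\le Ct$ for small $t$. Hence $v(\Omega\Delta B)$ is as small as we wish, uniformly in $N$, if $\la_0$ is small.

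Let $f=\zeta-1$ and $\bar f=\int f\,d\sigma$. Let $\Bad\subset\Sp$ be the set of rays with an entry point in $[a,2T]$, and let $v_{\rm out}=v(\Omega\cap\{z>T+h\})$. Since $v(\Omega)=1$ and $\Phi(1)=0$, identity \eqref{id} becomes
\begin{equation}\label{id0}
D(\Omega)=n\beta(\Omega)-\iint_{\Omega\Delta B}|w_0| .
\end{equation}

\emph{Step 2. The region $z>T$.} Let $v^+=v(\Omega^+)\le v(\Omega\Delta B)$. We combine Lemma \ref{cut} with \eqref{id} and \eqref{iso}, both applied to $\Omega^+$. As $w_0\le w$,
$$
n\beta_{[T,\infty)}-\iint_{\Omega\cap\{z>T\}}w_0\ \ge\ n\iota_{[T,2T]}+\frac12v^+\log\frac1{v^+}-\iint_{\Omega\cap\{z>T\}}\big(w(z)-w(z-T)\big).
$$
By \eqref{wdiff}, the part of the last integral where $z>T+h$ is at most $Cv_{\rm out}$. In that region $(z-T)/z\ge h/2$, so $v^+\ge(h/2)^2v_{\rm out}$. Thus $\frac12v^+\log\frac1{v^+}\ge(C+1)v_{\rm out}$ if $\la_0$ is small.

For $T<z<T+h$ the integrand is at most $C$. A ray outside $\Bad$ can meet $\Omega$ in this band only if $\zeta=T$, and $\sigma(\{\zeta=T\})\le\|f\|^2/\ep^2$. Hence
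\begin{equation}\label{band}
\iint_{\Omega\cap\{T<z<T+h\}}1\ \le\ \ep\|f\|^2+\sigma(\Bad).
\end{equation}
We conclude that
\begin{equation}\label{outer}
n\beta_{[T,\infty)}-\iint_{\Omega\cap\{z>T\}}w_0\ \ge\ n\iota_{[T,2T]}+v_{\rm out}-C\ep\|f\|^2-C\sigma(\Bad).
\end{equation}

\emph{Step 3. The region $z<T$.} On $(0,1)$ we have $|w_0|\le4z\log(1/z)\le4(1-z)$, and also $|w_0|\le2nz$. On $(1,T)$ we have $w_0\le4T^2(z-1)$. We estimate the integral of $|w_0|$ over $(\Omega\Delta B)\cap\{z<T\}$ on each ray.
\begin{itemize}
\item On a ray of $\Bad$ it is at most $C$.
\item Consider a ray outside $\Bad$ which lies in $\Omega$ just below $z=a$. The interval $(a,T)$ contributes at most $2T^2f^2$. If there are gaps in $(0,a)$, they lie below the last entry point $z_e<a$, and contribute at most $\int_0^{z_e}2nz\,dz=nz_e^2$.
\item On any other ray $\zeta=a$, and the integral is at most $2=2f^2/(1-a)^2$.
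\end{itemize}
Therefore
\begin{equation}\label{inner}
\iint_{(\Omega\Delta B)\cap\{z<T\}}|w_0|\le(2+C\ep)\|f\|^2+n\iota_{(0,a)}+C\sigma(\Bad).
\end{equation}
The same three cases, together with \eqref{band}, show that
\begin{equation}\label{vol}
v(\Omega\Delta\Omega_\zeta)\le CQ,\qquad\text{where}\quad Q=\|f\|^2+v_{\rm out}+\sigma(\Bad)+\iota_{(0,a)} .
\end{equation}

\emph{Step 4. The spectral gap.} On an eigenspace of $-\Delta$ with eigenvalue $\mu$, the map $\zeta\mapsto-\Delta g$ of Lemma \ref{dir} is multiplication by $\mu/(1+\ep\mu/N)$, which increases with $\mu$. By \eqref{orth}, $f-\bar f$ only involves eigenvalues $\mu\ge2N$. So \eqref{dir1} gives
$$
n\beta_{(a,T)}\ge(4-C\ep)\big(\|f\|^2-\bar f^{\,2}\big).
$$
By \eqref{entry} we also have $\beta_{(0,a)}\ge2\iota_{(0,a)}$, and
$$
\ep n\beta_{[a,T)}+n\iota_{[T,2T]}\ge\ep n\,\iota_{[a,2T]}\ge\ep na^2\sigma(\Bad).
$$
For $N$ large the last term absorbs the multiples of $\sigma(\Bad)$ in \eqref{outer} and \eqref{inner}. Inserting these estimates in \eqref{id0}, we find
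\begin{equation}\label{main}
D(\Omega)\ge(2-C\ep)\|f\|^2-4\bar f^{\,2}+v_{\rm out}+\sigma(\Bad)+\iota_{(0,a)} .
\end{equation}

\emph{Step 5. Conclusion.} We have $\|f\|^2\le a^{-2}v(\Omega\Delta B)$ and $v_{\rm out}\le v(\Omega\Delta B)$. Moreover, \eqref{main} gives $\sigma(\Bad)+\iota_{(0,a)}\le\la^2+4\|f\|^2$. Thus $Q\le\ep^2$ if $\la_0$ is small.

Now $|\zeta^q-1-qf|\le Cf^2$ and $v(\Omega)=1$. By \eqref{vol}, it follows that
$$
|\bar f|\le CQ,\qquad \la\le v(\Omega\Delta B)\le q\|f\|+CQ .
$$
The first inequality and \eqref{main} give $D(\Omega)\ge(1-C\ep)(Q+\|f\|^2)$. Since $\|f\|^2\le Q\le\ep^2$, and $q\le2+\ep$ for large $N$, the second gives $\la^2\le(2+C\ep)(Q+\|f\|^2)$. Hence $D(\Omega)\ge(\frac12-C\ep)\la^2$.
\end{proof}

\begin{cor}\label{linear}
There is a universal constant $C$ such that $C_N^*\le CN$ for all $N\ge2$.
\end{cor}

\begin{proof}
Let $\la_0$ and $N_0$ correspond to $c=1/4$. The finitely many dimensions $N<N_0$ are covered by \cite{FMP}. Let $N\ge N_0$ and $\la(\Omega)\ge\la_0$. Lemma \ref{flow} provides a set $\Omega_t$ with $\la(\Omega_t)=\la_0/2$. Since $\la(\Omega)\le2$,
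$$
n\delta(\Omega)\ge n\delta(\Omega_t)\ge\frac{\la_0^2}{16}\ge\frac{\la_0^2}{64}\,\la^2(\Omega).\qedhere
$$
\end{proof}

\section{Asymptotic behaviour of the optimal constant}\label{sec5}

For $u\in L^2(\gamma)$, the Gaussian counterpart of $m(\Omega)$ is
$$
M(u)=\sup_b\int\min\{u^2,e_b\}\,d\gamma .
$$
If $\int u^2d\gamma=1$, the left-hand side of \eqref{LS} is $(2-2M(u))^2$. We have $|M(u)-M(\tilde u)|\le\int|u^2-\tilde u^2|\,d\gamma$. By Jensen's inequality, $M(u)$ does not change if $u$ is regarded as a function of more variables.

\begin{lemma}\label{overlap}
Fix $T\ge1$. For a measurable $\zeta:\Sp\to[0,T]$, define $u_\zeta(x)=\zeta(x/|x|)$ on $\R^N$. Then $m(\Omega_\zeta)-M(u_\zeta)\to0$ as $N\to\infty$, uniformly in $\zeta$.
\end{lemma}

\begin{proof}
We compare $e_b$ with the ball $B_y$, where $y=b/\sqrt N$.

First, both overlaps are small when $|b|$ is large. Indeed,
$$
\int\min\{u_\zeta^2,e_b\}\,d\gamma\le T\int\sqrt{e_b}\,d\gamma=Te^{-|b|^2/8}.
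$$
If $R=T^{2/n}$, every point of $\Omega_\zeta\cap B_y$ satisfies $|x-y/2|^2\le R^2-|y|^2/4$. Hence $v(\Omega_\zeta\cap B_y)\le T^3e^{-|b|^2/16}$ as soon as $R^2\le2$.

Now let $|b|$ be bounded. The radial function of $B_y$ is $\rho(\theta)=y\cdot\theta+\sqrt{1-|y|^2+(y\cdot\theta)^2}$, and $v(\Omega_\zeta\cap B_y)=\int\min\{\zeta^q,\rho^N\}\,d\sigma$. With $\theta=x/|x|$,
$$
N\log\rho(\theta)-\log e_b(x)=(\sqrt N-|x|)\,b\cdot\theta+O\big((b\cdot\theta)^2+N^{-1}\big).
$$
Under $\gamma$ the variables $|x|$ and $\theta$ are independent, $\int(\sqrt N-|x|)^2d\gamma\le1$, and $\int(b\cdot\theta)^2d\sigma=|b|^2/N$. So this difference is $O(N^{-1/2})$ in $L^1(\gamma)$. To conclude, note that $t\mapsto\min\{\zeta^2,e^t\}$ is $T^2$-Lipschitz and that $\zeta^q-\zeta^2=O(1/N)$.
\end{proof}

\subsection{From functions to sets}

\begin{prop}\label{lower}
We have $K^*\le\liminf_{N\to\infty}C_N^*/N$. In particular $K^*<\infty$.
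\end{prop}

\begin{proof}
Let $u$ be admissible on $\R^k$, with $\int u^2d\gamma=1$. For $N>k$ set $\zeta(\theta)=u(\sqrt N\theta')$, where $\theta'=(\theta_1,\dots,\theta_k)$. The law of $\sqrt N\theta'$ converges in total variation to $\gamma$. Hence $v(\Omega_\zeta)=\int\zeta^qd\sigma\to1$. Moreover,
$$
p(\Omega_\zeta)=\int\sqrt{\zeta^4+\frac4{n^2}\zeta^2|\nabla\zeta|^2}\,d\sigma\le\int\Big(\zeta^2+\frac2{n^2}|\nabla\zeta|^2\Big)d\sigma ,
$$
and $|\nabla\zeta|^2\le N|\nabla u|^2(\sqrt N\theta')$. Therefore
$$
D(\Omega_\zeta)\le\frac{2N}n\int|\nabla u|^2(\sqrt N\theta')\,d\sigma-\int\Phi(\zeta)\,d\sigma\longrightarrow\D(u).
$$
Since $v(\Omega_\zeta)\to1$, this gives $\limsup n\delta(\Omega_\zeta)\le\D(u)$.

As $|x|/\sqrt N\to1$ in probability, $\int|u_\zeta^2(x)-u^2(x_1,\dots,x_k)|\,d\gamma\to0$. By Lemma \ref{overlap}, $m(\Omega_\zeta)\to M(u)$, and so $\la(\Omega_\zeta)\to2-2M(u)$. It remains to pass to the limit in $\la^2\le C_N^*\delta$ and to use Corollary \ref{linear}.
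\end{proof}

\subsection{From sets to functions}

We say that an admissible function $u$ on $\R^N$ is an \emph{$\ep$-model of $\Omega$ at level $m$} if
$$
\D(u)\le D(\Omega)+\ep,\qquad\Big|\int u^2d\gamma-v(\Omega)\Big|\le\ep,\qquad M(u)\le m+\ep .
$$
We begin with sets on which $z$ is bounded.

\begin{lemma}\label{core}
Given $T\ge1$ and $D_0,\ep>0$, the following holds for all large $N$. Every $\Omega\subset\{z<T\}$ with $D(\Omega)\le D_0$ has an $\ep$-model at level $m(\Omega)$.
\end{lemma}

\begin{proof}
Here $C$ depends only on $T$ and $D_0$, and $o(1)$ refers to $N\to\infty$, uniformly in $\Omega$. By \eqref{id}, $n\beta(\Omega)\le C$. Let $\eta>0$ be small, and define $\zeta$ by \eqref{zeta} with $a=\eta$. By \eqref{entry}, the rays with an entry point in $(a,T)$ have measure at most $C/(n\eta^2)=o(1)$. On the other rays, $\Omega$ and $\Omega_\zeta$ can differ only for $z<\eta$. Hence
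$$
v(\Omega\Delta\Omega_\zeta)+\Big|\iint_\Omega w-\int\Phi(\zeta)\,d\sigma\Big|\le C\eta+o(1).
$$
Let $g=(1-\frac\eta N\Delta)^{-1}\zeta$ and $u=u_g$. Since $\int|x|^{-2}d\gamma=1/(N-2)$, Lemma \ref{dir} gives
$$
2\int|\nabla u|^2d\gamma=\frac{2\|\nabla g\|^2}{N-2}\le n\beta(\Omega)+C\eta+o(1),\qquad\|\zeta-g\|^2\le C\eta .
$$
The functions $t^2$ and $t^2\log t^2$ are Lipschitz on $[0,T]$. So \eqref{id} and Lemma \ref{overlap} show that $u$ satisfies the three required inequalities with an error $C\sqrt\eta+o(1)$. Finally we multiply $u$ by a radial cut-off vanishing near $0$ and near infinity. As $N\ge3$, this produces an admissible function at an arbitrarily small cost.
\end{proof}

A general set may have several parts, concentrated around different centres. We remove them one at a time.

\begin{prop}\label{model}
Given $m_0,D_0,\ep>0$, the following holds for all large $N$. If $m\ge m_0$, every $\Omega$ with $v(\Omega)\le1$, $D(\Omega)\le D_0$ and $m(\Omega)\le m$ has an $\ep$-model at level $m$.
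\end{prop}

\begin{proof}
Suppose first that $v(\Omega)\le m$. The constant function $\sqrt{v(\Omega)}$ satisfies $M\le m$. By \eqref{iso} it also satisfies $\D=v\log(1/v)\le\frac NnD(\Omega)$. A cut-off of this constant is the required model.

We now prove the statement for the sets with $v(\Omega)\le jm_0$, and for all $D_0$ and $\ep$, by induction on $j$. The case $j=1$ has just been treated, and we may suppose that $v(\Omega)>m$. Along the path of Lemma \ref{flow}, $m(\Omega_t)$ is continuous and tends to $v(\Omega)$, while $D(\Omega_t)\le D(\Omega)$. After moving along this path and translating, we may therefore assume that
$$
m(\Omega)=v(\Omega\cap B)=m .
$$

\emph{Step 1. Choice of the cut.} Let
$$
e(T)=\int_{\Omega\cap\{z>T\}}\frac Tz(\log z+2)\,dv .
$$
Since $\int_3^z dT/\log T\le Cz/\log z$, Fubini's theorem gives $\int_3^\infty\frac{e(T)}{T\log T}\,dT\le C$, with $C$ universal. But $\int_3^\infty\frac{dT}{T\log T}=\infty$. Thus, for every small $\eta>0$, there is $T\in[3,T_\eta]$ such that $e(T)\le\eta$, where $T_\eta$ depends only on $\eta$. We cut $\Omega$ at this level. Lemma \ref{cut} and \eqref{id} give
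\begin{equation}\label{split}
D(\Omega^-)+D(\Omega^+)\le D(\Omega)+2\eta .
\end{equation}
The map $z\mapsto z-T$ multiplies $dv$ by $(1-T/z)^{q-1}\in[1-2T/z,1]$, so
\begin{equation}\label{splitv}
0\le v(\Omega)-v(\Omega^-)-v(\Omega^+)\le\eta .
\end{equation}

\emph{Step 2. The overlap of $\Omega^+$.} The part of $\Omega$ where $T<z<T/\sqrt\eta$ has normalized volume at most $\sqrt\eta$. A point with $z\ge T/\sqrt\eta$ is moved through the distance
$$
z^{2/n}\big(1-(1-T/z)^{2/n}\big)\le\frac{4T}n\,z^{2/n-1}\le\frac{8\sqrt\eta}n ,
$$
provided $N$ is large in terms of $\eta$. If its image lies in $B_y$, the point itself lies in the concentric ball of radius $1+8\sqrt\eta/n$, whose normalized volume is at most $1+C\sqrt\eta$. Since the map does not increase volumes,
$$
m(\Omega^+)\le m+C\sqrt\eta .
$$

\emph{Step 3. Gluing the models.} By \eqref{iso}, both terms on the left of \eqref{split} are nonnegative, so each is at most $D_0+2\eta$. Lemma \ref{core} gives an $\eta$-model $u_1$ of $\Omega^-$ at level $m$. Since $\Omega^-\supset\Omega\cap B$, we have $v(\Omega^+)\le(j-1)m_0$. The induction hypothesis then gives an $\eta$-model $u_2$ of $\Omega^+$ at level $m+C\sqrt\eta$.

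For $c\in\R^N$ let $u_2^c(x)=u_2(x-c)\sqrt{e_c(x)}$. The measure $(u_2^c)^2\gamma$ is a translate of $u_2^2\gamma$, so it has the same mass and $M(u_2^c)=M(u_2)$. An integration by parts shows that $\D(u_2^c)=\D(u_2)$. If $|c|$ is large, the supports of $u_1$ and $u_2^c$ are disjoint, and each measure $e_b\gamma$ gives mass at most $\eta$ to one of them. Then $u=u_1+u_2^c$ satisfies
$$
\D(u)=\D(u_1)+\D(u_2),\qquad M(u)\le\max\{M(u_1),M(u_2)\}+\eta .
$$
By \eqref{split} and \eqref{splitv}, $u$ is a $C\sqrt\eta$-model of $\Omega$ at level $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The first assertion is Corollary \ref{linear}. By Proposition \ref{lower}, $K^*$ is finite and at most $\liminf C_N^*/N$. We claim that
\begin{equation}\label{upper}
\limsup_{N\to\infty}\frac{C_N^*}N\le\max\Big\{\frac1{0.49},K^*\Big\}.
\end{equation}
Let $\la_0$ be given by Proposition \ref{local} with $c=0.49$, and fix a small $\eta>0$. Let $v(\Omega)=1$ and $\la=\la(\Omega)$, with $N$ large. If $\la<\la_0$, or if $D(\Omega)>2$, then $D(\Omega)\ge0.49\,\la^2$. So let $D(\Omega)\le2$.

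If $\la_0\le\la\le2-\eta$, we apply Proposition \ref{model} with $m=m(\Omega)\ge\eta/2$, and we use \eqref{LS} for the model divided by its norm in $L^2(\gamma)$. Since $\D(tu)=t^2\D(u)-t^2\log t^2\int u^2d\gamma$, this gives $\la^2\le K^*D(\Omega)+o(1)$ as $N\to\infty$, uniformly in $\Omega$. As $\la\ge\la_0$, we get
$$
(1-o(1))\la^2\le K^*D(\Omega).
$$
If $\la>2-\eta$, Lemma \ref{flow} provides a set with asymmetry $2-\eta$ and no larger deficit. Hence $(1-o(1))(1-\eta/2)^2\la^2\le K^*D(\Omega)$. Since $\eta$ is arbitrary, \eqref{upper} follows.

By Proposition \ref{capsule}, $\liminf C_N^*/N>2.05>1/0.49$. The maximum in \eqref{upper} is therefore equal to $K^*$, and $K^*\ge2.05$.
\end{proof}

\section{The optimal sets and some open questions}\label{sec6}

The optimal sets stay away from the ball uniformly in the dimension.

\begin{cor}
There is $\la_*>0$ such that, for every $N\ge3$, every minimizer $\Omega_N$ of $\F$ satisfies $\la(\Omega_N)\ge\la_*$. In particular, $\delta(\Omega_N)$ is of order exactly $1/N$.
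\end{cor}

\begin{proof}
For large $N$, Proposition \ref{capsule} gives $n\F(\Omega_N)<0.49$, and we apply Proposition \ref{local}. For each of the remaining dimensions we use the number $\alpha$ from the proof of Theorem \ref{thm1}. The last assertion follows from $\delta(\Omega_N)=\la^2(\Omega_N)/C_N^*$.
\end{proof}

Two questions are not settled here. The first is the value of $K^*$, which Theorem \ref{thm2} characterizes but does not compute; our only explicit information is $K^*\ge2.05$. The second is the shape of the optimal sets in a given dimension. In particular, we do not prove the conjecture of \cite{CL2,BCH} that the planar optimal set is a mask, with $C_2^*\approx2.5436$.

\end{document}
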